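\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}\newcommand{\HH}{\mathbb H}
\newcommand{\Oc}{\mathcal O}\newcommand{\Ac}{\mathcal A}\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}\newcommand{\Fc}{\mathcal F}\newcommand{\Lc}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\Nc}{\mathcal N}\newcommand{\Vc}{\mathcal V}
\newcommand{\mf}{\mathfrak m}\newcommand{\rhobar}{\overline\rho}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\op}{\mathrm{op}}\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
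\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\adj}{adj}

\title[Mod $\ell$ multiplicities for central simple algebras]{Mod $\ell$ multiplicities for unitary groups of arbitrary central simple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a definite unitary group attached to a central simple algebra $B$ of any degree $n$, ramified only at banal primes. We determine the patched module of its Shimura set, and hence the mod $\ell$ multiplicities of Hecke eigensystems. At each ramified prime we assume that the residual representation is unramified or has no triple Frobenius eigenvalue; this is automatic for $n\le5$. Manning treated $B=M_2(D)$ with $D$ a quaternion algebra, where the patched module is self-dual. We replace self-duality by a comparison of the basic loci of one Shimura variety at two conjugate primes.

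The multiplicity is a product of local factors, which depend on the numerators of the Hasse invariants of $B$ and need not be powers of $2$. At semisimple points with no triple eigenvalue they are products of Pell numbers.
\end{abstract}

\maketitle

\section{Introduction}

Taylor--Wiles--Kisin patching turns a space of automorphic forms into a module $M_\infty$ over a ring $R_\infty$ assembled from local deformation rings. The minimal number of generators of $M_\infty$ is the multiplicity of a mod $\ell$ Hecke eigensystem. If $R_\infty$ is regular then $M_\infty$ is free. In general the categorical Langlands conjectures \cite{Zhu,EGH} predict that it is a product of local modules.

Manning confirmed this in two singular situations: for quaternion algebras \cite{Man1}, and for unitary groups attached to $B=M_2(D)$, with $D$ a quaternion algebra ramified at banal primes \cite{Man}. In both cases the multiplicity is a power of $2$. His method is to show that $M_\infty$ is a square root of the canonical class. This requires $B\cong B^{\op}$, so that all Hasse invariants are $0$ or $1/2$. The introduction of \cite{Man} predicts the answer for division algebras of degree $4$ and leaves it open for lack of a duality. Here we allow every degree and all Hasse invariants.

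Let $F/F^+$ be a CM extension, and let $B$ be a nonsplit central simple $F$-algebra of degree $n$ with an involution of the second kind. Let $\Delta$ be the set of places of $F^+$ below the ramification of $B$. Each $v\in\Delta$ splits as $ww^c$, and $B_w=M_{r}(D_w)$ for a division algebra of invariant $s/d$, with $\gcd(s,d)=1$ and $n=rd$. We write $r_v,s_v,d_v$ when necessary, and $q=q_v$ for the order of the residue field. Put
\[
\lambda^s_i=\lceil is/d\rceil-\lceil (i-1)s/d\rceil,\qquad
m_s(t)=\#\{1\le h\le d-t:\lambda^s_h\ne\lambda^s_{h+t}\}.
\]
Let $P_1,P_2,\ldots=1,2,5,12,29,70,\ldots$ be the Pell numbers, $P_{m+1}=2P_m+P_{m-1}$. Let $\Oc$ be the ring of integers of a large enough finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $\F$.

\begin{thm}\label{main}
Assume that $F/F^+$ is unramified at all finite places, that $\ell>n$ is unramified in $F$, and that the places of $F^+$ above $\ell$ split in $F$. Assume that the unitary group $G$ of $B$ is compact at infinity. Let $K=\prod K_v$, with $K_v$ hyperspecial for $v\notin\Delta$ and maximal compact for $v\in\Delta$, and let $M(K)$ be the module of $\Oc$-valued functions on the Shimura set of level $K$. Let $\mf$ be a non-Eisenstein maximal ideal of its Hecke algebra $\T(K)$, with Galois representation $\rhobar:G_F\to\GL_n(\F)$, and put $\rhobar_v=\rhobar|_{G_{F_w}}$. Assume that:
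\begin{enumerate}
\item $\rhobar(G_{F(\zeta_\ell)})$ is adequate;
\item each $v\in\Delta$ is banal: $v\nmid\ell$ and $q_v^i\not\equiv1\pmod\ell$ for $1\le i\le n$;
\item for each $v\in\Delta$, either $\rhobar_v$ is unramified or its Frobenius eigenvalues have multiplicity at most $2$.
\end{enumerate}
Then
\[
\dim_\F M(K)/\mf M(K)=\prod_{v\in\Delta}\mu(\rhobar_v,s_v/d_v),
\]
where $\mu$ is the number of generators of the explicit local module of Definition \ref{def:M}.

The Frobenius eigenvalues of $\rhobar_v$ have the form $q^{i-1}\bar x_j$, with $1\le i\le d$ and $1\le j\le r$. If they have multiplicity at most $2$, then
\begin{equation}\label{pell}
\mu(\rhobar_v,s/d)\ \le\prod_{\substack{j,\,j',\ 0<t<d\\ \bar x_{j'}=q^t\bar x_j}}P_{m_s(t)+1},
\end{equation}
with equality if $\rhobar_v$ is unramified with semisimple Frobenius.
\end{thm}

We in fact determine $M_\infty$ itself, and not only its reduction (Theorem \ref{structure}). Condition (3) is automatic when $r_v\le2$, so it holds for every $B$ if $n\le5$ or $n$ is prime. In degree $4$ we recover Manning's theorems and prove his prediction at banal primes.

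\begin{cor}\label{four}
Let $n=4$, let $B$ be arbitrary, and assume the hypotheses of Theorem \ref{main} other than (3). Then the multiplicity is $2^a$, where $a$ counts the $v\in\Delta$ such that $d_v=2$ and $\rhobar_v$ is unramified with Frobenius conjugate to a multiple of $\diag(q_v^2,q_v,q_v,1)$. Moreover $R\cong\T(K)_\mf\cong\End_{\T(K)_\mf}M(K)_\mf$, where $R$ is the global deformation ring of \cite[\S7]{Man}.
\end{cor}

In higher degree the answer is not determined by $R_\infty$ alone. Take $n=10$, $d=5$, and $\rhobar_v$ unramified with Frobenius
\[
\diag(1,q,q,q^2,q^2,q^3,q^3,q^4,q^4,q^5).
\]
The local factor is $2$ if the invariant is $\pm1/5$ and $12$ if it is $\pm2/5$. More generally $r=2$, $t=1$ and $s/d=k/(2k+1)$ give the factor $P_{2k}$.

The proof starts, as in \cite{Man}, from duality. For general $B$ this says only that the classes of $M_\infty(B)$ and $M_\infty(B^{\op})$ add up to the canonical class. We compute their difference by changing the sign of one Hasse invariant at a time. Let $G'$ be the inner form of $G$ which is split at $v=ww^c$ and has signature $(rs,n-rs)$ at one infinite place. The basic loci of its Shimura variety at $w$ and at $w^c$ are uniformized by definite groups with opposite invariants at $v$. We show that, up to principal divisors, both patched modules are summands of the same piece of the patched cohomology of this variety. The global Galois action forces that piece to be $\bigwedge^{rs}\rho$ tensored with a line bundle. Monodromy locates the two summands inside it, and the unknown line bundle cancels.

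The geometric tools are the spectral action of Fargues--Scholze \cite{FS} and the Igusa stacks of Daniels--van Hoften--Kim--Zhang \cite{DHKZ}. Yang \cite{Yang} used an Igusa sheaf to prove Ihara's lemma for definite unitary groups at banal primes, and van Hoften--Sempliner \cite{vHS} combine Igusa stacks with the spectral action to compare inner forms. Twisting by an integral approximation to the Newton point, which is what $\lambda^s$ is, comes from Zhu's conjectures \cite[\S4]{Zhu}. We do not use any categorical equivalence, such as that of \cite{Zhu2}.

One would like to remove condition (3). It enters only through the topological assertions (1) and (2) of Theorem \ref{local}, which we have not proved at ramified points with a triple eigenvalue. We also have no closed formula for $\mu$ in the presence of triple eigenvalues.

\subsection*{Outline of the paper}
Part 1 defines the local modules and carries out a computation on $\Bun_n$. Part 2 contains the global argument. Part 3 proves the facts about the local models that are summarized in Theorem \ref{local}; it is independent of Part 2.

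\part{Local Theory}

Throughout this part $L$ is a $p$-adic field whose residue cardinality $q$ is banal, $q^{1/2}\in\Oc$, and $n=rd$ with $d\ge2$. We fix a lift $\varphi$ of arithmetic Frobenius, so that monodromy operators multiply $\varphi$-eigenvalues by $q$.

\section{Models for local deformation rings}\label{sec:models}

Let $\bar r:G_L\to\GL_n(\F)$ have a lift which is unipotent on inertia and whose monodromy has $r$ Jordan blocks of size $d$. Let $R(\bar r)$ be the framed deformation ring of this type, called $R^\square(\bar r,\mathrm{st}_{d,\ldots,d})$ in \cite{Man}. The eigenvalues of $\bar r(\varphi)$ form $r$ \emph{strings} $\bar x_j,q\bar x_j,\ldots,q^{d-1}\bar x_j$. By banality the distinct eigenvalues fall into maximal chains $\alpha,q\alpha,q^2\alpha,\ldots$, none of which closes up.

For $\alpha\in\F^\times$, let $V_\alpha$ be a free $\Oc$-module lifting the generalized $\alpha$-eigenspace. Let $Y_0$ be the scheme of tuples $x\in\A^r_\Oc$ and $\Phi_\alpha\in\End V_\alpha$ with
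\[
\det(T-\Phi_\alpha)=\prod_{(i,j):\ q^{i-1}\bar x_j=\alpha}(T-q^{i-1}x_j).
\]
Let $Y_0^\reg$ be the open set where all $\Phi_\alpha$ are cyclic. On it the $q^{i-1}x_j$-eigenspace of $\Phi_\alpha$ is a line bundle $\Ec_{ij}$. Now add maps $N_\alpha:V_\alpha\to V_{q\alpha}$ with $\Phi_{q\alpha}N_\alpha=qN_\alpha\Phi_\alpha$. Over the generic point of $\A^r_\Oc$ these form the vector bundle $\bigoplus_{i<d,\,j}\Hom(\Ec_{ij},\Ec_{i+1,j})$, whose coordinates we call $z_{ij}$. Let $Y$ be the closure of this bundle in the space of all $(x,\Phi,N)$, and let $Y^\reg$ be the preimage of $Y_0^\reg$. The pair $(\bar x,\bar r)$ defines an $\F$-point $y$ of that space.

\begin{lemma}\label{model}
\begin{enumerate}
\item We have $y\in Y$. There is a natural map $\Oc[x]^{S_r}\to R(\bar r)$, and the localization of $R(\bar r)\otimes_{\Oc[x]^{S_r}}\Oc[x]$ at $\bar x$ is a power series ring over $\widehat\Oc_{Y,y}$.
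\item $Y^\reg$ is a vector bundle over $Y_0^\reg$, and is smooth over $\A^r_\Oc$.
\item The geometric fibres of $Y\to\A^r_\Oc$ are irreducible of constant dimension, and $Y^\reg$ is dense in each. Its complement has codimension at least $2$ in $Y$ and in $Y_\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[Theorem 4.15]{Man}, $R(\bar r)$ is a power series ring over a completed local ring of $Y'$, the closure of the set of $(\Phi,N)$ for which $N$ has $r$ blocks of size $d$. On $Y'$ the characteristic polynomials have the shape above. Successive division along each chain recovers from them the polynomials $\prod_{\bar x_j=\alpha}(T-x_j)$. So $Y'$ maps to the quotient of $\A^r$ by the stabilizer of $\bar x$ in $S_r$. Its pullback to $\A^r$ is finite free over $Y'$, hence torsion free over $\Oc[x]$, and has the same generic fibre as $Y$. It is therefore $Y$.

(2) Rescale the $\Phi_\alpha$ by powers of $q$ along each chain, so that $\Phi$ commutes with $N$ and each string contributes a single eigenvalue $x_j'$. Locally on $Y_0^\reg$, over a ring $A$, write $V_\alpha=A[T]/(gh)$ and $V_{q\alpha}=A[T]/(gh')$, where $g$ accounts for the strings containing both $\alpha$ and $q\alpha$. The maps sending $1$ into $h'A[T]/(gh')$ form a subbundle with the correct generic fibre, so they form $Y^\reg$. The characteristic polynomial map is smooth on cyclic matrices.

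(3) Let $H=\prod\GL(V_\alpha)$. Stratify a fibre by the isomorphism classes of the generalized eigenspaces of $\Phi$, as graded modules over $N$. There are finitely many strata. In the endomorphism algebra of a module with $e$ indecomposable summands, the nilpotent elements form an irreducible set of codimension $e$. Hence the set of all pairs $(\Phi,N)$ of a given class is irreducible of dimension $\dim H-e$, where $e$ is the number of Jordan blocks of $N$. Since $N^d=0$ on $Y$, we have $e\ge r$, with equality for only one class. Every component of a fibre has at least the generic dimension $\dim H-r$. So the fibres are irreducible of that dimension. Each of them meets $Y^\reg$, and those with distinct $x_j'$ lie in it.
\end{proof}

For $\nu=(\nu_{ij})\in\Z^n$ put $\Ec^\nu=\bigotimes\Ec_{ij}^{\nu_{ij}}$. We regard $\lambda^s$ as the element of $\Z^n$ with entries $\lambda^s_{ij}=\lambda^s_i$.

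\begin{defn}\label{def:M}
For $s$ prime to $d$, let $\Lc_s=\Ec^{\lambda^s}$ and $\cM_s=\Gamma(Y^\reg,\Lc_s)$. This is a finite $\Oc(Y)$-module by Lemma \ref{model}(3). Put $\mu(\bar r,s/d)=\dim_\F\cM_s\otimes\F(y)$.
\end{defn}

The fibres of $Y^\reg\to\A^r_\Oc$ are integral, so a line bundle on $Y^\reg$ is determined by its generic fibre. There $\bigotimes\Ec_{ij}$ and the canonical bundle of $Y_0$ are trivial. Thus $\Lc_s$ depends only on $s$ modulo $d$. Since $\lambda^s+\lambda^{-s}=(1,0,\ldots,0,-1)$ on each string,
\begin{equation}\label{omega}
\omega_{Y^\reg}\cong\bigotimes_{i<d,\,j}\Ec_{ij}\otimes\Ec_{i+1,j}^{-1}\cong\Lc_s\otimes\Lc_{-s}.
\end{equation}

The following theorem collects the results of Part 3.

\begin{thm}\label{local}
Assume that $\bar r$ is unramified, or that all $V_\alpha$ have rank at most $2$.
\begin{enumerate}
\item The fibre $Y_{\bar x}$ is geometrically unibranch at $y$.
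\item The preimage of $Y^\reg$ in the henselization of $Y_{\overline\F}$ at $y$ is connected and has no connected \'etale double cover.
\item If all $V_\alpha$ have rank at most $2$, then \eqref{pell} holds for $\bar r$, with equality if $\bar r$ is unramified with semisimple Frobenius. If $r=d=2$, then $\mu=1$ for all other $\bar r$.
\end{enumerate}
\end{thm}

\section{Hecke operators on $\Bun_n$}\label{sec:bun}

For $m\le n$ and an $\Oc$-algebra $A$, let $\Dc_A$ be the category of compact objects of $D_{\mathrm{lis}}(\Bun_m,A)$. We use the following results of \cite{FS}.
\begin{itemize}
\item Sheaves on the stratum $i_b$ of a bundle $b$ are complexes of smooth representations of a group $J_b$, and $J_1=\GL_m(L)$. Semistable strata are open. An object is compact if and only if it has finitely many nonzero stalks, all compact. It is ULA if and only if its stalks are admissible (Chapter V and \S VII.7).
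\item Perfect complexes on the stack of $L$-parameters act on $\Dc_A$ (Theorem X.0.1). The bundle attached to a representation $W$ of $\GL_m$ acts, Weil equivariantly, by the Hecke operator $T_W$, which preserves ULA objects. We identify the dual group so that $T_\std$ raises degrees by one.
\item The resulting parameters are compatible with parabolic induction and, up to explicit unramified twists, with $i_{b!}$. For $\GL_m$ they are the usual semisimple parameters (\S IX.7). In characteristic $0$ the same holds for inner forms, by \cite[Theorem 1.0.3]{HKW}.
\end{itemize}

We will apply $T_W$ in the first argument of $\Hom$, so we label an unramified parameter by the eigenvalues $\Theta$ of $\varphi$ on its dual. Suppose that $\Theta\subset A^\times$ consists of $m$ elements whose differences are units. Let $\Dc_\Theta\subset\Dc_A$ consist of the ULA objects killed by a power of the ideal of this point of the coarse moduli space. On a formal neighbourhood of the point, the universal representation is the sum of its Frobenius eigenlines. Tensor products of these lines give autoequivalences $T_\nu$ of $\Dc_\Theta$, for $\nu\in\Z^\Theta$, with $T_\nu T_{\nu'}=T_{\nu+\nu'}$; compare \cite[\S X.2]{FS} and \cite{Zou}. For minuscule $W$ we have $T_W=\bigoplus T_\nu$, summed over the weights of $W$. For $I\subset\Theta$ write $\nu(I)=\sum_{\theta\in I}\nu_\theta$.

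\subsection{Eisenstein series}
Let $A=\Bbbk$ be an algebraically closed field of characteristic $\ell$. For an ordering $o=(o_1,\ldots,o_m)$ of $\Theta$, let $I(o)$ be the corresponding normalized principal series. Consider the stack of bundles with a full flag of subbundles whose $c$-th graded piece has degree $\nu_{o_c}$. Let $\Eis(o,\nu)$ be the $!$-pushforward to $\Bun_m$ of the rank one local system given by the inducing character of $I(o)$, modulus factor included (see \cite{HHS}). Thus $\Eis(o,0)=i_{1!}I(o)$. The next lemma is a simple case of the filtration studied by Hamann \cite{Ham}.

\begin{lemma}\label{eis}
Up to shift, $\Eis(o,\nu)\cong T_\nu\, i_{1!}I(o)$.
\end{lemma}

\begin{proof}
A flag in a bundle induces, by saturation, a flag in any modification of length one. Stratify the modifications by the index $c$ of the graded piece that changes. Over the stack of modified flagged bundles, the $c$-th stratum is a bundle of affine spaces. By excision, $T_\std\Eis(o,\nu)$ has a Weil equivariant filtration whose pieces are shifts of the $\Eis(o,\nu+e_{o_c})$. By class field theory the Weil group acts on the $c$-th piece through the character labelled $o_c$. These characters are distinct, so the filtration splits into Frobenius eigenspaces. This proves the claim for $\nu\ge0$, by induction. The general case follows because $T_{(1,\ldots,1)}$ is twisting by a line bundle of degree one.
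\end{proof}

\begin{lemma}\label{generate}
The objects $\Eis(o,\nu)$ generate $\Dc_\Theta$ as a thick subcategory. If $b$ is unstable and $i_{b!}\sigma\in\Dc_\Theta$, then $i_{b!}\sigma$ is generated by those $\Eis(o,\nu)$ for which, for some initial segment $I$ of $o$, $\nu(I)$ is the degree of the first Harder--Narasimhan step of $b$.
\end{lemma}

\begin{proof}
The stalks of objects of $\Dc_\Theta$ have cohomology of finite length, and irreducible representations are compact by banality. So it suffices to treat $i_{b!}\sigma$ with $\sigma$ irreducible. We use induction on $m$.

Suppose $b$ is unstable, with graded pieces $b_c$, and write $\sigma=\boxtimes\sigma_c$. By uniqueness of the Harder--Narasimhan filtration, $i_{b!}\sigma$ is the parabolic Eisenstein series of $\boxtimes\, i_{b_c!}\sigma_c$. The parameters of the $\sigma_c$ are unramified twists of subsets of $\Theta$. By induction and transitivity, $i_{b!}\sigma$ is generated by objects $\Eis(o,\nu)$ of the stated kind, where $o$ orders one fixed multiset. Every element of $\Theta$ occurs in $T_\std\, i_{b!}\sigma$, so the filtration in the previous proof shows that this multiset is $\Theta$.

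Suppose $b=1$. By banality $\sigma$ lies in the principal block, which is the category of modules over the Iwahori--Hecke algebra $\mathcal H$, of finite global dimension. Let $\mathfrak z$ be the maximal ideal of the centre given by $\Theta$. Tensor a finite projective resolution of $\sigma$ with the Koszul complex of $\mathfrak z$. The result has $\sigma$ as a summand, and is built from summands of sums of copies of $\mathcal H/\mathfrak z$. As the elements of $\Theta$ are distinct, $\mathcal H/\mathfrak z$ corresponds to $\bigoplus_o I(o)$.

This covers all objects of degree $0$. Any other degree is moved to $0$ by some $T_\nu$, and we conclude by Lemma \ref{eis}.
\end{proof}

\subsection{Unramified representations of $\GL_r(D)$}
Let $\Lambda_0=\Oc[x_1^{\pm1},\ldots,x_r^{\pm1}]$, let $\Lambda$ be its localization at $(\varpi)$, and let $\KK$ be its fraction field. Let $\Theta$ consist of the $\theta_{ij}=\gamma q^{i-1}x_j$, for a fixed power $\gamma$ of $q^{1/2}$. Put
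\[
\alpha_{ij}=e_{i+1,j}-e_{ij}\quad(i<d),\qquad \kappa_{ij}(\nu)=\nu_{1j}+\cdots+\nu_{ij}.
\]
The components of the universal monodromy operator give commuting natural transformations
\begin{equation}\label{zeta}
\zeta_{ij}:T_{\alpha_{ij}}\to\mathrm{id}.
\end{equation}
Let $W$ be an exterior power of $\std$ or of its dual. On
\[
\Hom(T_WX,\Fc)=\bigoplus_\nu\Hom(T_\nu X,\Fc),
\]
$\varphi$ has the generalized eigenvalue $\theta^\nu$ on the summand $\nu$. Monodromy is, up to sign, the sum of the maps from summand $\nu$ to summand $\nu+\alpha_{ij}$ induced by the $\zeta_{ij}$.

Let $s$ be prime to $d$ and let $b$ be semistable of rank $n$ and slope $s/d$, so that $J_b=\GL_r(D)$. Identify the Hecke algebra of $\GL_r(\Oc_D)$ with $\Lambda_0^{S_r}$ so that the tautological character has parameter $\Theta$. Put
\[
\Ac_s=i_{b!}\Big(\cInd_{\GL_r(\Oc_D)}^{J_b}\Oc\otimes^{\mathbf L}_{\Lambda_0^{S_r}}\Lambda_0\Big).
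\]
This is a Koszul complex on a compact object. Over $\Lambda$ it is given by the generic unramified principal series, whose reduction is absolutely irreducible, and it lies in $\Dc_\Theta$. Call $\lambda\in\Z^n$ a \emph{rounding} if $\kappa_{ij}(\lambda)\in\{\lfloor is/d\rfloor,\lceil is/d\rceil\}$ for all $i,j$. Both $\lambda^s$ and $\lambda^s+\alpha_{ij}$ are roundings.

\begin{prop}\label{act}
With coefficients in $\KK$:
\begin{enumerate}
\item for every rounding $\lambda$, the object $T_{-\lambda}\Ac_s$ is in the image of $i_{1!}$;
\item up to shift, $T_{-\lambda^s}\Ac_s\cong i_{1!}\pi$, for an irreducible representation $\pi$ which does not depend on $s$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over an algebraic closure $\Bbbk$ of $\Lambda/\varpi$. Call two orderings equivalent if they agree on every pair $\{\theta_{ij},\theta_{i+1,j}\}$. Equivalent orderings give isomorphic principal series and hence, by Lemma \ref{eis}, isomorphic $\Eis(o,\nu)$ up to shift.

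Suppose $\RHom(\Ac_s,\Eis(o,\nu))\ne0$. Then $\Eis(o',\nu)$ has a nonzero stalk at $b$ for every $o'$ equivalent to $o$, so $b$ has a flag with the corresponding degrees. Semistability gives $\nu(I)\le|I|s/d$ for every initial segment $I$ of $o'$. We can take for $I$ any whole string. We can also take $\{\theta_{1j},\ldots,\theta_{ij}\}$ if $\theta_{ij}$ precedes $\theta_{i+1,j}$, and its complement in the string otherwise. The total degree is $rs$, so $\kappa_{dj}(\nu)=s$, and for $i<d$
\begin{equation}\label{ineq}
\begin{aligned}
\kappa_{ij}(\nu)&\le\lfloor is/d\rfloor&&\text{if $\theta_{ij}$ precedes $\theta_{i+1,j}$,}\\
\kappa_{ij}(\nu)&\ge\lceil is/d\rceil&&\text{otherwise.}
\end{aligned}
\end{equation}

Let $X=T_{-\lambda}\Ac_s$, which has degree $0$. If $\RHom(X,\Eis(o,\nu))\ne0$, then \eqref{ineq} applies to $\nu+\lambda$. So $\kappa_{dj}(\nu)=0$, while $\kappa_{ij}(\nu)\le0$ in the first case and $\kappa_{ij}(\nu)\ge0$ in the second. For any initial segment $I$ of $o$ this gives
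\[
\nu(I)=\sum_{i<d,\,j}\kappa_{ij}(\nu)\big(1_I(\theta_{ij})-1_I(\theta_{i+1,j})\big)\le0.
\]
By Lemma \ref{generate}, $\RHom(X,i_{b'!}\sigma)=0$ whenever $b'$ is unstable and $i_{b'!}\sigma\in\Dc_\Theta$. If $X$ had a nonzero unstable stalk, we could take $b'$ most special among such points and $\sigma=i_{b'}^*X$, and this $\RHom$ would contain the identity of $\sigma$. So $X=i_{1!}\Pi$ for some complex $\Pi$.

Now take $\lambda=\lambda^s$. As $is/d\notin\Z$ for $0<i<d$, \eqref{ineq} shows that $\RHom(\Pi,I(o))=0$ unless every $\theta_{i+1,j}$ precedes $\theta_{ij}$. So the Jacquet modules of the cohomology of $\Pi$ involve only this one equivalence class of orderings. Exactly one irreducible representation $\pi$ has an exponent in this class, namely the unique irreducible subrepresentation of the corresponding $I(o)$. Hence all constituents of $\Pi$ are $\pi$. Like $\Ac_s$, the complex $\Pi$ has only scalar endomorphisms and no self-extensions in negative degree. A nonzero map from its top cohomology to its bottom cohomology, through $\pi$, then shows that $\Pi$ is a shift of $\pi$.

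Over $\Lambda$ the stalks of $T_{-\lambda}\Ac_s$ are admissible, so (1) follows by Nakayama's lemma. For the same reason the stalk of $T_{-\lambda^s}\Ac_s$ at $1$ is a shift of a flat lift of $\pi$. Its generic fibre is absolutely irreducible and has an exponent in the same class of orderings. This characterizes it independently of $s$.
\end{proof}

\part{Global Theory}

We assume the hypotheses of Theorem \ref{main}. The sign conventions for Satake parameters, Frobenius and Hasse invariants can only exchange $s$ with $-s$, and we fix them as follows. Of the two mutually dual Galois representations attached to an eigenform, $\rho$ is the one whose restriction to $W_{F_w}$ is, up to semisimplification and a Tate twist, dual to the parameter of Section \ref{sec:bun}. The invariant is $s/d$ if $G(F_v^+)=B_w^\times$ is the inner form $J_b$ with $b$ of slope $s/d$. Formula \eqref{pell} does not depend on these choices, because $\lambda^{-s}_i=-\lambda^s_{d+1-i}$. We suppress Tate twists; the constant $\gamma$ is chosen to absorb the one above.

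\section{Patching}\label{sec:patch}

By a \emph{pair} we mean any $(G,K)$ as in Theorem \ref{main} with the given $\Delta$ and $d_v$; the $s_v$ may vary. Let $(G^{\op},K^{\op})$ be the pair obtained from $B^{\op}$ by inversion. Fix a finite set $\Sigma'$ of finite places of $F^+$, outside $\Delta$ and not above $\ell$. We require that the Frobenius elements of $F$ above its split places meet every conjugacy class of $\rhobar(G_F)$. For $u\in\Sigma'$ let $R_u$ be the unramified lifting ring, which is a power series ring over $\Oc$. For $v\in\Delta$ let $R_v=R(\rhobar_v)$.

\begin{thm}[{\cite[Theorem 7.2, Propositions 6.1 and 6.5]{Man}}]\label{patch}
There are a power series ring $R_\infty$ over $\widehat\bigotimes_{v\in\Delta\cup\Sigma'}R_v$, a map $S_\infty\to R_\infty$ from a power series ring over $\Oc$ of the same dimension, and $R_\infty$-modules $M_\infty(G,K)$, such that:
\begin{enumerate}
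\item $M_\infty(G,K)$ is finite free over $S_\infty$, has generic rank at most $1$ over $R_\infty$, and has fibre $M(K)/\mf M(K)$ at the closed point;
\item $M_\infty(G^{\op},K^{\op})\cong\Hom_{S_\infty}(M_\infty(G,K),S_\infty)$;
\item the Hecke algebra of $K_v$ acts through $\Lambda_0^{S_r}\to R_v$ for $v\in\Delta$, and through an injection into $R_v[1/\ell]$ for $v\in\Sigma'$.
\end{enumerate}
\end{thm}

Part (2) comes from the pairing of \cite[\S5.2]{CHT}, which is recalled for arbitrary $B$ in the proof of \cite[Proposition 6.5]{Man}. Part (3) is local-global compatibility. The framings at $\Sigma'$ are not present in \cite{Man}. They only enlarge the finite dual Selmer group that the Taylor--Wiles primes of \cite{Th} must kill.

We patch with an ultrafilter, as in \cite[\S\S8--9]{Sch}. Let $Q_\iota$ be the Taylor--Wiles sets, and let $\mf_\iota$ be the maximal ideals, including the usual Hecke operators at $Q_\iota$. For an open ideal $\mathfrak a$ and almost all $\iota$, the diamond operators make $S_\infty/\mathfrak a$ a rank one local system at the parahoric level $K_0(Q_\iota)$. Then $M_\infty$ is the inverse limit over $\mathfrak a$ of the ultraproducts of the modules $H^0(X_{K_0(Q_\iota)},S_\infty/\mathfrak a)_{\mf_\iota}$.

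Let $R'$ be obtained from $R_\infty$ by adjoining the $x_j$ at every $v\in\Delta$, as in Lemma \ref{model}(1), and then extending the residue field to $\overline\F$ and completing. The map $R_\infty\to R'$ is flat and local, with Artinian Gorenstein closed fibre. Put $M'(G,K)=M_\infty(G,K)\otimes R'$.

Let $\mathsf S\subset R'$ be the power series ring generated by the $x_j$ and the $R_u$. Let $U\subset\Spec R'$ be the preimage of $\prod_vY_v^\reg$, and let $U^\circ\subset U$ be the generic fibre of $\Spec R'\to\Spec\mathsf S$. By Lemma \ref{model}, $R'$ is reduced and equidimensional, the morphism $U\to\Spec\mathsf S$ is regular, and the complement of $U$ has codimension at least $2$.

\begin{lemma}\label{pic}
The ring $R'$ is a domain, $\Pic U=\Pic U^\circ$, and this group has no $2$-torsion.
\end{lemma}

\begin{proof}
By Theorem \ref{local}(1) the closed fibre over $\mathsf S$ is irreducible. It has dimension $\dim R'-\dim\mathsf S$, and its generic point $\eta$ lies in $U$. Let $g\in\mathsf S$ be zero or prime. By counting dimensions, every component of $V(g)\subset\Spec R'$ contains $\eta$. The normalization $\mathsf S'$ of $\mathsf S/g$ is local with residue field $\overline\F$. So $R'_\eta\otimes_{\mathsf S}\mathsf S'$ is local, and it is normal because $\mathsf S\to R'_\eta$ is regular. Its subring $R'_\eta/g$ is therefore a domain. Thus $R'$ is a domain, and each prime $g$ cuts out a prime divisor of $U$. Every prime divisor of $U$ missing $U^\circ$ arises in this way, so $\Pic U=\Pic U^\circ$.

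A class of order $2$ gives a connected \'etale double cover of $U$. The normalization $R''$ of $R'$ in it is a complete local domain. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, $\Spec R''/\varpi$ stays connected after removing a closed set of codimension $2$. So the cover stays connected over the special fibre of $U$. But $H^1$ of that special fibre with coefficients in $\Z/2$ vanishes. This follows from Theorem \ref{local}(2), the K\"unneth formula for direct images over $\overline\F$, and base change along the regular map from henselization to completion.
\end{proof}

In particular $R_\infty$ acts faithfully on our module $M_\infty(G,K)\neq0$. The universal deformations therefore patch to a representation
\[
\rho:\Gamma=\prod_\iota G_F\to\GL_n(R_\infty).
\]
We embed $G_F$ in $\Gamma$ diagonally. At places above $\Delta\cup\Sigma'$, $\rho$ is conjugate to the universal local lift.

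\begin{lemma}\label{dense}
At every point of $U^\circ$, the image of $\rho$ is Zariski dense in $\GL_n$.
\end{lemma}

\begin{proof}
Let $H^0$ be the identity component of the closure. A Frobenius element at a split place of $\Sigma'$ has algebraically independent eigenvalues. So it generates a dense subgroup of a maximal torus, which lies in $H^0$. The image of the normal subgroup $\rho^{-1}(H^0)$ in $\rhobar(G_F)$ meets every conjugacy class, so it is everything. Hence $H^0$ acts absolutely irreducibly. A connected irreducible subgroup containing a maximal torus is $\GL_n$.
\end{proof}

If $M_\infty(G,K)\ne0$, then $M'(G,K)$ is maximal Cohen--Macaulay of rank one, and so is invertible on $U$. We define the \emph{defect}
\[
c(G,K)=[M'(G,K)]-\sum_{v\in\Delta}[\Lc_{s_v}]\in\Pic U^\circ,
\]
where $\Lc_{s_v}$ is pulled back from $Y_v^\reg$.

\section{A Shimura variety at two conjugate primes}\label{sec:flip}

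Fix a pair $(G,K)$ with $M_\infty(G,K)\ne0$, and a place $v=ww^c\in\Delta$ with $d=d_v\ge3$. Choose $0<s<d/2$ with $s\equiv\pm s_v\pmod d$, and put $W=\bigwedge^{rs}\std$.

There is an inner form $G'$ of $G$ which is split at $v$, has signature $(rs,n-rs)$ at one infinite place, and agrees with $G$ elsewhere. Indeed the only obstruction is a parity, and each of the two changes alters it by $rs$ \cite[\S2]{Cl}. The group $G'$ has a compact Shimura variety $\Sh$ of abelian type, with reflex field $F$. Of the two conjugate Shimura data, we take the one for which the next proposition holds with $W$ rather than $W^\vee$. Neatness is arranged by passing to a normal subgroup of index prime to $\ell$ at an auxiliary banal place and taking invariants.

\begin{prop}\label{igusa}
Let $u$ be a place of $F$ above $p\ne\ell$, split over $F^+$, at which $G'$ is $\GL_n(F_u)$. Fix a level $K^u$ away from $u$ and a finite $\Oc$-algebra $A$ killed by a power of $\ell$. There is a complex $\Fc_u$ on $\Bun_n$, functorial in the level and the Hecke correspondences prime to $p$, such that:
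\begin{enumerate}
\item up to shift and twist, naturally in $\Pi$ and equivariantly for $W_{F_u}$,
\[
\RHom(T_Wi_{1!}\Pi,\Fc_u)\cong\RHom_{\GL_n(F_u)}(\Pi,R\Gamma(\Sh_{K^u,\overline F},A));
\]
\item for $b$ semistable of slope $s/d$, the stalk $i_b^*\Fc_u$ is the space of smooth $A$-valued functions on $G_u(F^+)\backslash G_u(\A_{F^+,f})/K^u$. Here $G_u$ is the definite inner form which is $J_b$ at $u$ and $G'$ at the other finite places.
\end{enumerate}
\end{prop}

\begin{proof}
For any datum of abelian type and any $p$, \cite[\S\S1.2, 1.4 and 5]{DHKZ} constructs an Igusa stack over the stack of bundles. It also shows that the cohomology at infinite level at $p$ is the stalk at $1$ of the Hecke operator of the Hodge cocharacter, applied to the direct image of the constant sheaf. Our cocharacter is trivial at the other places above $p$, and there we take derived invariants under the level. This defines $\Fc_u$, and (1) follows by adjunction.

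Part (2) is basic uniformization. It is not treated in \cite{DHKZ}, but here it reduces to the PEL case. Let $Z$ be the torus of elements of $F^\times$ of rational norm. As in \cite{RSZ}, the product of our datum with a CM datum for $Z$ is of PEL type. By uniqueness \cite{Kim}, its Igusa stack is the product of those of the two factors. Its fibre at $b$ classifies the basic reductions of the abelian varieties up to isogeny, with trivializations of the isocrystal and of the Tate modules prime to $p$. By \cite[Corollary 6.29, Theorem 6.30]{RZ} these reductions form one isogeny class on each copy of the Shimura variety in the moduli space, with automorphism group $Z\times\mathrm{Res}\,G_u$. (These arguments take place in the isogeny category; the condition $p\ne2$, imposed in \cite{RZ} for the study of lattice chains, does not enter them.) So the fibre is the adelic quotient of $Z\times\mathrm{Res}\,G_u$. Dividing by $Z(\A_f)$ gives (2).
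\end{proof}

We apply this at $w$ and $w^c$, identifying $G'(F_v^+)$ with $\GL_n(F_w)$ both times. At $w^c$ this changes the identification by the transpose inverse, so $W$ becomes $W^\vee$ and $s$ becomes $-s$. Write $W^+=W$, $W^-=W^\vee$, and let $\Fc^\pm$ be the two complexes. We obtain pairs $(G^\pm,K^\pm)$ with invariants $\pm s/d$ at $v$. By the Hasse principle for adjoint groups, one of the $G^\pm$ is $G$. We choose the level of $\Sh$ away from $v$ so that this pair is $(G,K)$.

\subsection{Patched cohomology}
Let $S$ be the completion of $S_\infty\otimes\Lambda_0$ at the maximal ideal given by $\bar x$. For open $\mathfrak a\subset S$, form $\Fc^\pm_{\iota,\mathfrak a}$ at level $K_0(Q_\iota)$ with coefficients in the local system $S/\mathfrak a$. For $X\in\Dc_{\Lambda_0}$ put
\[
\MM^\pm(X)=\varprojlim_{\mathfrak a}\ \operatorname*{ultraprod}_\iota\ \Ext^*(X,\Fc^\pm_{\iota,\mathfrak a})_{\mf_\iota},
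\]
where all degrees are added together. This is a module over $\T$, the product over $\iota$ of the abstract Hecke $S$-algebras. We omit from $\T$ the places that share a residue characteristic with $\Delta$. There is a natural map $\T\to R'$. Its image contains $R_\infty$, as the global deformation rings are generated by traces.

For a compact complex $\Pi$ of representations of $\GL_n(F_w)$, define $\HH(\Pi)$ in the same way from the right side of Proposition \ref{igusa}(1). It carries an action of $\Gamma$, and
\begin{equation}\label{two}
\MM^+(T_{W^+}i_{1!}\Pi)\cong\HH(\Pi)\cong\MM^-(T_{W^-}i_{1!}\Pi),
\end{equation}
equivariantly for the Weil groups at $w$ and $w^c$ respectively. The category $\Dc_\KK$ is the idempotent completion of $\Dc_{\Lambda_0}\otimes\KK$. So after tensoring with $\KK$ these functors and isomorphisms extend to coefficients in $\KK$.

\begin{lemma}\label{coh}
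\begin{enumerate}
\item $\MM^\pm(\Ac_{\pm s})\otimes_\T\Oc_{U^\circ}\cong M'(G^\pm,K^\pm)|_{U^\circ}$.
\item $\HH(\Pi)\otimes_\T\Oc_{U^\circ}$ is coherent.
\item Every Jordan--H\"older factor of its generic fibre, as a $\Gamma$-module, is $W(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{igusa}(2), the value of $\MM^\pm$ on $i_{b!}\cInd\Lambda_0$ is $M_\infty(G^\pm,K^\pm)\otimes_{S_\infty}S$. The Koszul complex defining $\Ac_{\pm s}$ equates two actions of $\Lambda_0^{S_r}$ on this module. As $\Lambda_0$ is flat over $\Lambda_0^{S_r}$, it has cohomology in a single degree, and we conclude by Theorem \ref{patch}(3).

(2) All the ultraproducts involved are finite, so $\HH$ takes triangles to long exact sequences. We may thus assume that $\Pi$ is compactly induced from a pro-$p$ subgroup $K_v'$. We are then patching perfect complexes over the group rings of the diamond operators, and it suffices to bound the ranks of their minimal models. These are the dimensions of the localized cohomology groups with coefficients in $\F$ at level $K_0(Q_\iota)$.

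At a Taylor--Wiles prime the Iwahori--Hecke algebra over $\F$ is $\F[\Z^n\rtimes S_n]$, and $\ell>n$. Let $\chi$ be the character of $\Z^n$ given by the Frobenius eigenvalues. Its stabilizer lies in the Weyl group of the parahoric. So the localized cohomology at parahoric level and at hyperspecial level both equal the invariants of this stabilizer in the $\chi$-part at Iwahori level. The ranks are therefore bounded by $\dim H^*(\Sh_{K^vK'_v},\F)$.

(3) We follow the method of \cite{BLR,Nek}. Apply Proposition \ref{igusa}(1) at a split place $u$ of hyperspecial level, with $\Pi=\cInd_{K_u}\Oc$. The Cayley--Hamilton theorem on the stack of parameters shows that Frobenius at $u$ satisfies the Hecke polynomial of $W$. By Chebotarev, for each $g\in\Gamma$ there is then a polynomial over $\T$ which lifts the characteristic polynomial of $W(\rho)(g)$, and whose value at $g$ is nilpotent on $\HH(\Pi)$.

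Let $V$ be a constituent over an algebraic closure of the function field. The eigenvalues of each $g$ on $V$ are among those on $W(\rho)$. This persists on the Zariski closure of $\Gamma$ in $\GL_n\times\GL(V)$. The kernel of its projection to $\GL_n$ is normal and acts unipotently on the irreducible module $V$, so it is trivial. By Lemma \ref{dense}, $V$ is an irreducible representation of $\GL_n$ whose weights are weights of $W$. Since $W$ is minuscule, $V=W$.
\end{proof}

\subsection{Changing the sign of an invariant}

\begin{prop}\label{flip}
Both modules $M_\infty(G^\pm,K^\pm)$ are nonzero, and
\[
c(G^+,K^+)=c(G^-,K^-).
\]
\end{prop}

\begin{proof}
We suppose that $G=G^+$; the other case is symmetric. Let $\Vc(\Pi)$ be the reflexive hull of $\HH(\Pi)\otimes_\T\Oc_{U^\circ}$. Let $\pi$ be as in Proposition \ref{act}(2). By part (1) of that proposition, $T_{-\alpha_{ij}}i_{1!}\pi=i_{1!}\pi_{ij}$ for some complex $\pi_{ij}$. For $\Pi=\pi$ or $\pi_{ij}$, the first isomorphism of \eqref{two} gives a decomposition $\Vc(\Pi)=\bigoplus_\nu\Vc(\Pi)_\nu$ over the weights of $W$. We have
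\begin{equation}\label{pieces}
\Vc(\pi)_{\lambda^s}\cong M'(G^+,K^+)|_{U^\circ},\qquad\Vc(\pi_{ij})_{\nu+\alpha_{ij}}=\Vc(\pi)_\nu,
\end{equation}
the latter whenever $\nu$ and $\nu+\alpha_{ij}$ are both weights.

\emph{Step 1: ranks.} The \emph{type} of a weight $\nu$ is the tuple $(n_j)=(\kappa_{dj}(\nu))$. The decomposition by types is cut out by the eigenvalues of $\varphi$, both on $\Vc(\Pi)$ and on $W(\rho)$. Order the weights of one type by $\nu<\nu+\alpha_{ij}$. There is a least and a greatest weight, and all maximal chains have length $h=\sum n_j(d-n_j)$. As the $\zeta_{ij}$ commute, $N^h$ is a nonzero integer multiple of the composite along any maximal chain. In particular it factors through every summand of that type.

On the corresponding part of $W(\rho)$, the operator $N^h$ has generic rank one. Suppose the generic fibre of $\Vc(\Pi)$ has length $e$. By Lemma \ref{coh}(3), $N^h$ has rank at least $e$ on each type, so each summand has rank at least $e$. The total rank is $e\dim W$, so each has rank exactly $e$. By \eqref{pieces}, $e=1$ for $\pi$, and then for each $\pi_{ij}$.

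\emph{Step 2: lattices.} By Lemma \ref{dense}, $W(\rho)$ is absolutely irreducible at every point of $U^\circ$. So at a point of codimension one its stable lattices are all homothetic. Hence there are line bundles $\Nc$ and $\Nc_{ij}$, and $\Gamma$-equivariant isomorphisms
\[
\Vc(\pi)\cong W(\rho)\otimes\Nc,\qquad\Vc(\pi_{ij})\cong W(\rho)\otimes\Nc_{ij}.
\]
The transformation \eqref{zeta} gives a morphism $\pi\to\pi_{ij}$ of complexes of representations. The induced map $\Vc(\pi_{ij})\to\Vc(\pi)$ commutes with $\Gamma$, so it is $1\otimes z'_{ij}$ for some $z'_{ij}:\Nc_{ij}\to\Nc$. By \eqref{pieces}, each component $\Vc(\pi)_\nu\to\Vc(\pi)_{\nu+\alpha_{ij}}$ of $N$ is a component of this map. It therefore has the same divisor as $z'_{ij}$, whatever $\nu$ is. Every $\alpha_{ij}$ occurs in a maximal chain of type $(s,\ldots,s)$, so $z'_{ij}\ne0$.

\emph{Step 3: $z'_{ij}$ and $z_{ij}$ have the same divisor class.} We now have two descriptions of $N$ on $\Vc(\pi)$. One uses the summands $\Vc(\pi)_\nu$ and the $z'_{ij}$. The other uses the summands $\Ec^\nu\otimes\Nc$ and the $z_{ij}$. In each type the least summand is the same in both, being the extreme eigenspace of $\varphi$.

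Suppose $r=1$. Comparing the divisors of $N^h$ shows that each $z'_{i1}$ vanishes only along the divisors $z_{i'1}=0$. Here $Y_v$ is an affine space and these are coordinate hyperplanes, so they are principal and prime, or empty. Both classes are then zero.

Suppose $r\ge2$, and fix a point of codimension one. Its residue field has characteristic $0$. The $z_{ij}$ define a normal crossings divisor, so $\sum\ord z_{ij}\le1$. Renumber the strings so that $z_{ij}$ is a unit for $j>1$. Since
\[
r-1\le rs\le r(d-1)/2\le(r-1)(d-1),
\]
there is a type $(0,n_2,\ldots,n_r)$ with $0<n_j<d$ for $j>1$. On it $N^h$ is nonzero at our point, so $z'_{ij}$ is also a unit for all $j>1$.

Now take the type $(1,n_2-1,n_3,\ldots,n_r)$, and write its chain length as $h=d-1+h'$. The order of vanishing of $N^h$ gives $\sum_i\ord z'_{i1}=\sum_i\ord z_{i1}$. If this is $0$ we are done. Otherwise exactly one $z_{i1}$ and one $z'_{i'1}$ vanish, both to order one. Consider the largest power of $N$ which is nonzero on the least summand at our point. Its exponent is $i-1+h'$ in one description and $i'-1+h'$ in the other. So $i=i'$, and the divisors agree.

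\emph{Step 4: conclusion.} Follow a chain from the least weight of type $(s,\ldots,s)$ up to $\lambda^s$. By Step 3, $[\Vc(\pi)_\nu]=[\Ec^\nu]+[\Nc]$ at every stage. By \eqref{pieces},
\[
[M'(G^+,K^+)]=[\Lc_s]+[\Nc].
\]

Now use the second isomorphism of \eqref{two}. By Proposition \ref{act}(2) the same $\pi$ serves for $-s$, so we are decomposing the same sheaf $\Vc(\pi)=W(\rho)\otimes\Nc$, for which we already know $e=1$. As $\rho$ is conjugate self-dual, the Weil group at $w^c$ acts on $W(\rho)$ through $W^\vee(\rho|_{G_{F_w}})$. Steps 1--3 apply, with each string read in the opposite order. They show that $M'(G^-,K^-)$ has rank one and
\[
[M'(G^-,K^-)]=[\Lc_{-s}]+[\Nc].
\]
The invariants at the other places are unchanged, so the defects agree.
\end{proof}

\section{The structure of $M_\infty$}

\begin{thm}\label{structure}
For $\Sigma'$ large enough, $M'(G,K)$ is isomorphic to the pullback of $\boxtimes_{v\in\Delta}\cM_{s_v}$ to $R'$.
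\end{thm}

\begin{proof}
Apply the construction of Section \ref{sec:flip} in turn at each $v$ with $d_v\ge3$. At the remaining places $s_v\equiv-s_v$ already. We reach a pair whose group has the local invariants of $G^{\op}$, and so is $G^{\op}$. Call its level $K_1$. After conjugation, $K_1$ differs from $K^{\op}$ only at finitely many inert places, where both are hyperspecial. These pairs do not depend on the patching data, so we may include those places in $\Sigma'$. Proposition \ref{flip} gives $c(G,K)=c(G^{\op},K_1)$.

Restriction and trace through $K_1\cap K^{\op}$ give maps in both directions between $M_\infty(G^{\op},K_1)$ and $M_\infty(G^{\op},K^{\op})$. Their composites are products of spherical Hecke operators of positive degree at $\Sigma'$. By Theorem \ref{patch}(3) these are invertible on $U^\circ$. Hence $c(G,K)=c(G^{\op},K^{\op})$.

On the other hand, Theorem \ref{patch}(2) gives
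\[
[M'(G,K)]+[M'(G^{\op},K^{\op})]=[\omega_U].
\]
By \eqref{omega}, this says $c(G,K)=-c(G^{\op},K^{\op})$. So $2c(G,K)=0$, and Lemma \ref{pic} shows that $M'(G,K)|_U\cong\bigotimes_v\Lc_{s_v}$.

A maximal Cohen--Macaulay module is the module of its sections over $U$. By flat base change, the sections of the right side are the pullback of $\boxtimes\cM_{s_v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{four}]
Take fibres at the closed point in Theorem \ref{structure}, and apply Theorems \ref{patch}(1) and \ref{local}(3). This proves Theorem \ref{main}.

Let $n=4$. Places with $d_v=4$ contribute $1$. If $d_v=2$, the only possible factor in \eqref{pell} has $t=1$ and $m_1(1)=1$, and equals $P_2=2$. With the last sentence of Theorem \ref{local}, this gives $2^a$.

Moreover $\Lc_{s_v}\cong\Lc_{-s_v}$ for all $v$, since $Y_v$ is an affine space when $d_v=4$. So $M'$ is self-dual, and by faithfully flat local descent so is $M_\infty$. As $R_v$ is formally smooth when $d_v=4$, the ring $R_\infty$ and the module $M_\infty$ now have all the properties used in \cite[\S8]{Man}. The two isomorphisms follow as they do there.
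\end{proof}

\part{Computations}

It remains to prove Theorem \ref{local}. We use the purity theorem \cite[X, 3.4]{SGA2}: finite \'etale covers are unaffected by removing a closed subset of codimension at least $2$ from a regular scheme, or of codimension at least $3$ from a local complete intersection.

\section{Unramified points}

Work over $\overline\F$, and suppose that $N=0$ at $y$. Scaling $N$ contracts $Y$ onto $Y_0$, and $Y^\reg\to Y_0^\reg$ is a vector bundle. By the contraction principle for $\mathbb G_m$-equivariant complexes, the derived direct image of $\Z/2$ has the same stalk at $y$ for $Y^\reg\subset Y$ as for $Y_0^\reg\subset Y_0$. The same holds for the fibres over $\bar x$.

The fibre of $Y_0$ is a product of nilpotent cones, so it is normal. Thus the smooth dense open subset $Y^\reg_{\bar x}$ has connected preimage in the henselization at $y$, which proves (1). The scheme $Y_0$ is a complete intersection. Its noncyclic locus has codimension at least $2$ in each fibre over $\A^r$ and misses the generic fibre. So it has codimension at least $3$, and purity gives (2).

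\section{Points with no triple eigenvalue}

Assume that all $V_\alpha$ have rank at most $2$. A \emph{block} is a pair of strings with $\bar x_{j'}=q^t\bar x_j$ and $0\le t<d$; if $t=0$ we choose an order. The two strings share $k=d-t$ eigenvalues, with spaces $V_1,\ldots,V_k$, and every space of rank $2$ belongs to exactly one block. Put
\[
X_h=q^{1-h}\Phi|_{V_h}-q^tx_j,\qquad\delta=x_{j'}-q^tx_j.
\]
Then $X_h$ has eigenvalues $0$ and $\delta$, with eigenlines $\Ec_{t+h,j}$ and $\Ec_{h,j'}$. The maps $N_h:V_h\to V_{h+1}$ satisfy $N_hX_h=X_{h+1}N_h$. The elements $\delta$ of the various blocks are part of a coordinate system on $\A^r$.

Every other $N_\alpha$ which is not identically zero carries a single string; call it \emph{thin}. Its source has rank one or is the last space of a block. Its target has rank one or is the first space of a block.

\subsection{A graded ring}
For each block take column vectors $u_h,v_h$ of length two for $1\le h\le k$, and scalars $a_h,b_h$ and $2\times2$ matrices $N_h$ for $1\le h<k$. Put $g_h=(u_h\ v_h)$ and $D_h=\diag(a_h,b_h)$, and impose the relations
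\begin{equation}\label{rel}
\begin{aligned}
N_hg_h&=g_{h+1}D_h,&\adj(N_h)\,g_{h+1}&=g_h\adj(D_h),\\
\det N_h&=\det D_h,&\det g_h&=\det g_{h+1}.
\end{aligned}
\end{equation}
Let $C$ be the tensor product of these $\Oc$-algebras, with a free variable $z$ for each thin map and free variables for the remaining coordinates on $\A^r$. Set
\[
\delta=\det g_h,\qquad X_h=\det(u_h,\cdot)\,v_h,\qquad N_\alpha=z\det(u_k,\cdot)\,u'_1\quad\text{for thin }N_\alpha.
\]
In the last formula $u_k$ and $u_1'$ belong to the source and the target, and a factor is omitted if that space has rank one.

Grade $C$ by the lattice with a basis vector $e_h$ for each space of rank $2$:
\[
\deg u_h=-\deg v_h=e_h,\qquad\deg a_h=-\deg b_h=e_h-e_{h+1},\qquad\deg z=-e_k-e'_1,
\]
with the same omissions, and with the other variables in degree $0$. After inverting the $\delta$, $\Spec C$ is the torus torsor over $Y$ of bases $u_h$ of the lines $\ker X_h$.

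\begin{lemma}\label{CM}
The ring $C$ is a domain, and each $\delta$ is prime in it. The same holds modulo $\varpi$.
\end{lemma}

\begin{proof}
It suffices to show that the algebra of one block, and its quotient by $\delta$, are $\Oc$-flat with geometrically integral fibres. This is clear for $k=1$, so let $k\ge2$.

If $D_h$ is replaced by a general matrix, then \eqref{rel} says that two split octonions have product zero and norm zero. These are the ten quadrics defining the cone over the spinor tenfold, which is Cohen--Macaulay of dimension $11$ over every field \cite[\S\S3.4--3.5]{BK}. Our scheme is cut out of a product of $k-1$ such cones by $2(k-1)+4(k-2)$ linear equations. Its expected dimension is thus $5k-1$. The open set $\delta\ne0$ is smooth and irreducible of this dimension.

Stratify $\delta=0$ by whether each $g_h$ has two, one or no nonzero columns. These conditions have codimension $c_h=0$, $1$ or $3$ among singular matrices. For fixed $g_h$ and $g_{h+1}$, the solutions $(N_h,a_h,b_h)$ of \eqref{rel} form:
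\begin{itemize}
\item a linear space of dimension $2$, if one of the two matrices has two nonzero columns;
\item a set of dimension at most $3$, if one of them is nonzero;
\item a set of dimension $5$, if both vanish.
\end{itemize}
So a stratum has dimension at most
\[
5k-2-\sum_hc_h+\sum_{h<k}\min(c_h,c_{h+1})\le5k-2-\max_hc_h.
\]
It follows that the linear equations form a regular sequence, so the algebra is flat with Cohen--Macaulay fibres. Also $\delta$ is a nonzerodivisor on each fibre, and $\delta=0$ is irreducible.

Where all $u_h\ne0$, choose bases locally so that $u_h=\binom10$ and $v_h=\binom{\xi_h}{\delta}$. The relations become
\begin{equation}\label{chart}
N_h=\begin{pmatrix}a_h&\beta_h\\0&b_h\end{pmatrix},\qquad f_h:=a_h\xi_h+\beta_h\delta-b_h\xi_{h+1}=0.
\end{equation}
Where all $\xi_h\ne0$ we can solve for the $a_h$. So $\delta=0$ is generically reduced, hence reduced.
\end{proof}

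\subsection{The singularities}
We prove parts (1) and (2) of Theorem \ref{local}, working over $\overline\F$. Let $\widetilde Y$ be the quotient by the torus of the open set where all $u_h\ne0$. It classifies points of $Y$ together with lines $\mathsf L_h\subset\ker X_h$ such that $N_h\mathsf L_h\subset\mathsf L_{h+1}$, and such that thin maps kill $\mathsf L_k$ and land in $\mathsf L_1$. So $\widetilde Y\to Y$ is proper and surjective, and it is an isomorphism over $Y^\reg$.

A fibre is a product, over the blocks, of varieties of chains $(\mathsf L_h)$ with $N_h\mathsf L_h\subset\mathsf L_{h+1}$, in which some of the lines are prescribed. Forgetting the last line maps such a variety onto another of the same kind, with fibres points or projective lines. By induction the fibres of $\widetilde Y\to Y$ are connected and have $H^1(-,\Z/2)=0$.

By \eqref{chart}, $\widetilde Y$ and $\widetilde Y_{\bar x}$ are local complete intersections. The complement of $Y^\reg$ in $\widetilde Y$ is the union of the sets $\delta=\xi_h=0$, which have codimension at least $2$ by Lemma \ref{CM}. Suppose the differentials $df_h$ are linearly dependent at a point of $\widetilde Y$ or of $\widetilde Y_{\bar x}$, and let $h$ be the least index in the relation. Then $\delta=\xi_h=\xi_{h+1}=a_h=0$ at that point. Since $a_h$ is a free coordinate on $\delta=\xi_h=\xi_{h+1}=0$, the singular locus has codimension at least $3$ in $\widetilde Y$ and at least $2$ in $\widetilde Y_{\bar x}$.

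Thus $\widetilde Y_{\bar x}$ is normal, and (1) follows from the connectedness of the fibres. By purity and proper base change, the groups $H^0$ and $H^1$ in (2) are those of the fibre over $y$. This proves (2).

\subsection{Counting generators}
Let $\nu$ be the degree whose entries on each block are $\nu_h=\lambda^s_h-\lambda^s_{t+h}$. Then $\nu=0$ on blocks with $t=0$. For $t>0$,
\[
\nu_1+\cdots+\nu_h=\lceil hs/d\rceil+\lceil ts/d\rceil-\lceil(h+t)s/d\rceil\in\{0,1\},
\]
and the full sum is $1$. So the $m_s(t)$ nonzero entries are $+1,-1,\ldots,+1$ in that order. In particular all initial and final partial sums are nonnegative.

Let $\overline C$ be the quotient of $C$ by the coordinates on $\A^r$ and the entries of all $X_h$ and $N_\alpha$. By \eqref{rel}, it is the polynomial ring over $\Oc$ in the $u,v,a,b,z$ modulo the monomials
\[
u_hv_h,\quad a_hu_{h+1},\quad b_hu_h,\quad a_hv_h,\quad b_hv_{h+1},\quad a_hb_h,\quad zu_ku'_1,
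\]
where a vector stands for either of its coordinates.

\begin{lemma}\label{count}
The module $\overline C_\nu$ is free of rank $\prod P_{m_s(t)+1}$, the product being over the blocks. Also $\overline C_0=\Oc$.
\end{lemma}

\begin{proof}
Take a nonzero monomial of degree $\nu$ or $0$. Suppose that it contains a variable $z$ whose target is the first space of a block. After all the variables $z$ are deleted, the degree has positive initial partial sums on that block. Let $h$ be the first index for which $a_h$ does not occur, or $h=k$ if all occur. Then $u_2,\ldots,u_h$ do not occur, and the $h$-th partial sum can be positive only if $u_1$ occurs. In the same way, using the $b_h$, if the source of $z$ is the last space of a block then $u_k$ occurs. So the monomial is divisible by $zu_ku_1'$, a contradiction.

Thus no $z$ occurs, and we may treat each block separately. If $u_h$ occurs, no variable of negative $e_h$-degree does. So the $e_h$-degree is $1$, $u_h$ occurs once, and no other variable involves $e_h$. The same holds for $v_h$, with degree $-1$. For degree $0$ this leaves only the $a_h$ and $b_h$, and $a_hb_h=0$ forces the monomial to be $1$.

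For degree $\nu$, the monomial selects a subset of the nonzero entries of $\nu$, with a choice of one of two coordinates at each. On each complementary interval only the $a_h$ and $b_h$ internal to it occur. Since $a_hb_h=0$, their exponents are uniquely determined, and they exist exactly when $\nu$ sums to zero on the interval. By alternation, this means that the interval contains an even number of nonzero entries. We are therefore counting tilings of a row of $m=m_s(t)$ cells by dominoes and by squares of two colours. Their number is $1$ for $m=0$ and $2$ for $m=1$, and it satisfies the Pell recursion.
\end{proof}

The relations \eqref{rel} are homogeneous for the total degree. So graded Nakayama and the equality $\overline C_0=\Oc$ show that $C_0$ is generated by $x$ and the entries of $\Phi$ and $N$. Hence $C_0=\Oc(Y)$.

By Lemma \ref{CM}, each $\delta$ is prime in $C_0$, and $C_0$ becomes regular when they are inverted. So $C_0$ is normal. The module $C_\nu$ becomes $\Ec^{\lambda^s}$ when the $\delta$ are inverted. It is cut out of this localization by one valuation condition at each $\delta$, so it is reflexive. The reflexive modules $C_\nu$ and $\cM_s$ agree away from principal prime divisors, so $\cM_s\cong C_\nu$.

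By Lemma \ref{count}, $\cM_s$ is therefore generated by $\prod P_{m_s(t)+1}$ elements. This is its exact fibre dimension at a point where all $X_h$ and $N_\alpha$ vanish, that is, when $\bar r$ is unramified with semisimple Frobenius.

Finally let $r=d=2$. Then $\cM_s$ is free unless $t=1$. In that case $k=1$ and $\nu=e_1$. If $X_1$ or some $N_\alpha$ is nonzero at $y$, then the product of a coordinate of $u_1$ with an element of degree $-e_1$ is a unit at $y$, so $C_\nu$ is free there. This completes the proof of Theorem \ref{local}.

\end{document}
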